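# The McKay correspondence for K-theory and Chow motives in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G ⊂ SL_n(ℂ) be any finite group and Y any projective crepant resolution of ℂⁿ/G. We prove that the algebraic and topological K-groups of Y are isomorphic, with integer coefficients, to the G-equivariant K-groups of ℂⁿ. We then prove that the rational motive of a projective crepant resolution of any Gorenstein orbifold is isomorphic to the orbifold motive. There is no restriction on the dimension or on the groups.

## 1. Introduction

Reid's McKay principle [R1, R2] predicts that the geometry of a crepant resolution Y → M/G is the G-equivariant geometry of M. Its first instance in [R2, §1] is that the homology and K-theory of a crepant resolution of ℂⁿ/G should be the representation theory of G.

### Previous results

*K-theory.* The prediction is due to Gonzalez-Sprinberg and Verdier for n = 2 [GV]. It holds whenever a derived McKay equivalence is known. The main such cases are:

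- n ≤ 3, and G-Hilbert schemes with sufficiently small fibres (Bridgeland–King–Reid [BKR]);
- symplectic groups (Bezrukavnikov–Kaledin [BK]);
- abelian groups (Kawamata [Kaw]).

*Arbitrary groups.* Batyrev [Ba] and Denef–Loeser [DL] computed the Betti numbers of Y. Lupercio–Poddar [LP] and Yasuda [Y] extended this to all Gorenstein orbifolds. Motivic integration gives identities in completed Grothendieck rings, and these are not known to determine motives, Chow groups or K-groups. To my knowledge, it was not known for general G even that K₀(Y) is finitely generated, or that CH\*(Y)_ℚ is finite-dimensional.

*Motives.* Isomorphisms of Chow motives were known for semismall resolutions, such as symplectic ones, through [dCM] and [Kal]. Multiplicative refinements are known for surfaces [FT] and for certain symplectic varieties [FTV]. Crepant resolutions are usually not semismall.

### New results

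If g has eigenvalues exp(2πi r_j) with 0 ≤ r_j < 1, put age(g) = Σ r_j.

**Theorem A.** *Let G ⊂ SL(V) be finite, n = dim V, and let f: Y → V/G be a projective crepant resolution with central fibre C = f⁻¹(0).*

1. *K₀(Y) is free abelian, of rank the number of irreducible representations of G. For every smooth variety Z and every m ≥ 0, the map K₀(Y) ⊗ K_m(Z) → K_m(Y×Z) is bijective. In particular K_m(Y) ≅ K_m^G(V) for all m.*
2. *The map K₀(Y) → K⁰_top(Y) is bijective, and K¹_top(Y) = 0. The Euler pairing between K₀(Y) and the Grothendieck group of coherent sheaves on C is perfect over ℤ.*
3. *The rational motive of Y is ⊕_{[g]} ℚ(age g)[2 age g], summed over the conjugacy classes of G. In particular the cycle maps CHⁱ(Y)_ℚ → H²ⁱ(Y,ℚ) are bijective.*
4. *If n ≤ 4, then (3) holds with integer coefficients. Thus H\*(Y,ℤ) has a ℤ-basis of algebraic cycles, with one element for each conjugacy class.*

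Ito and Reid already assert that algebraic cycles span H\*(Y,ℚ) [IR, after Conjecture 1.1]. We do not use this. What is new in (3) is the motive, including injectivity of the cycle map.

A *Gorenstein orbifold* is a smooth separated complex Deligne–Mumford stack 𝒳 with trivial generic stabilizer, whose stabilizers act on tangent spaces with determinant 1. We assume its coarse space X is quasi-projective. Let I_α be the coarse spaces of the components of the inertia stack, a_α their ages, and π_α: I_α → X the natural finite maps.

**Theorem B.** *For every projective crepant resolution f: Y → X there is an isomorphism of rational motives over X,*

$$f_*\mathbb Q_Y\;\cong\;\bigoplus_\alpha \pi_{\alpha*}\mathbb Q_{I_\alpha}(-a_\alpha)[-2a_\alpha].$$

*Hence CHⁱ(Y)_ℚ ≅ ⊕_α CH^{i−a_α}(I_α)_ℚ, and likewise for higher Chow groups. If X is projective, there is an isomorphism of rational Chow motives*

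$$\mathfrak h(Y)\cong\mathfrak h_{\rm orb}(\mathcal X):=\bigoplus_\alpha \mathfrak h(I_\alpha)(-a_\alpha).$$

This is the additive part of the motivic crepant resolution conjecture discussed in [FT, §2], in every dimension. It also shows that all projective crepant resolutions of X have isomorphic motives, as Wang's conjectures on K-equivalence predict [W].

The comparison isomorphisms are additive and depend on choices. We do not prove the derived McKay conjecture.

### Method

We start from the strategy of Perroni and Rahm [PR, §6], who compute the cohomology of crepant resolutions of three-dimensional Bianchi orbifolds. They separate the deepest singular points from their complement, where the singularities are families of lower-dimensional ones with monodromy. They then glue by Mayer–Vietoris. At the deepest points they quote the known three-dimensional correspondence.

In higher dimensions there is no such result to quote. Our main observation is that *the complement determines the deepest point*. Scaling acts on the volume form of Y with positive weight. A residue computation uses this to turn information on Y∖C into a decomposition of the diagonal of the fixed locus. The Perroni–Rahm decomposition then becomes an induction on dimension, provided that it is carried out equivariantly for the monodromy.

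The residue computation was suggested by the window theorems of [HL, BFK]. The gluing lemma in §5 is modelled on arguments in [VZ, JMW].

### Conventions

Varieties are complex, quasi-projective and reduced, but may be reducible. Fibre products carry the reduced structure.

We write K^Γ(Z) for the Grothendieck group of Γ-equivariant coherent sheaves on Z. We use its standard properties [Th; CG, Ch. 5]: localization, descent, induction, homotopy invariance for torsors under vector bundles, and the projective bundle and self-intersection formulas.

For A smooth, a ∈ K^Γ(Z₁×A) and b ∈ K^Γ(A×Z₂), the convolution a∘b is the pushforward to Z₁×Z₂ of the derived tensor product of a and b over A. We use it only when this pushforward is proper on the support.

## 2. Geometry of the resolution

### 2.1 Local models

**Lemma 1.** *Let H ⊂ SL(V) be finite, and write V = V^H ⊕ W as H-modules. Let U → V/H be étale, let u ∈ U be a closed point over V^H×{0}, and let Y_U → U be a projective crepant resolution.*

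*After shrinking U around u, the resolution Y_U is the pullback of V^H×Y_H, where Y_H → W/H is a projective crepant resolution to which scaling lifts. No shrinking is needed if U → V/H is an open immersion.*

*Proof.* Choose a scaling-equivariant resolution R → W/H whose exceptional prime divisors D_k are smooth. Let R_U and D_{k,U} be the pullbacks to U of V^H×R and V^H×D_k.

The ring 𝒪(D_k) is a graded domain, finite over 𝒪(W/H). It is therefore nonnegatively graded with degree zero part ℂ, and its spectrum has exactly one point over 0. By Stein factorization, the fibre of D_k over 0 is nonempty and connected. So exactly one component of the smooth variety D_{k,U} meets the fibre over u. Remove from U the images of the other components. Now every D_{k,U} is irreducible. For an open immersion this is automatic.

The variety U is ℚ-factorial, so Y_U carries an effective exceptional divisor D with −D relatively ample [KM, 2.62 and 5.15]. After replacing D by a multiple, Y_U is the blow-up of the direct image J ⊂ 𝒪_U of 𝒪(−D).

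Since U has canonical singularities, a divisor of discrepancy zero appears on every resolution. So the components of D occur among the D_{k,U}. Let d_k ≥ 0 be their coefficients. The ideal J is defined by vanishing to order at least d_k along each D_{k,U}. By flat base change, it is the pullback of the homogeneous ideal J₀ on W/H which is the direct image of 𝒪_R(−Σ d_k D_k).

Let Y_H be the blow-up of J₀. Blowing up commutes with flat base change, so V^H×Y_H pulls back to Y_U. Thus Y_H is smooth and crepant over a neighbourhood of 0, and hence everywhere by scaling. ∎

### 2.2 The scaling action

Until the end of §4, let X = V/G and let f: Y → X be as in Theorem A. By Lemma 1 with U = X, the scaling action of T = 𝔾_m lifts to Y. Its fixed locus F ⊂ C is smooth and projective.

A *symmetry group* is a group Γ = Γ₀ × (torus) acting linearly on V such that:

- Γ₀ is finite and contains G, with its given action, as a normal subgroup;
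- the induced action on X lifts to Y.

The action on V need not be faithful, and Γ = G is allowed. The action on Y commutes with T and factors through Γ̄ = Γ/G.

Embed Y equivariantly for Γ̄×T in the projective space of a representation. Each component of F lies in the projectivization of one T-weight space. Let F₁, …, F_s be the Γ-orbits of components, listed by nondecreasing weight. Put

$$Y_i^+=\{y:\lim_{t\to0}ty\in F_i\},\qquad Y_i^-=\{y:\lim_{t\to\infty}ty\in F_i\}.$$

Write N_i⁺ ⊕ N_i⁻ for the normal bundle of F_i, split by the sign of the weights. Properness of f and the Białynicki-Birula theorem [BB] give the following.

- The Y_i⁺ partition Y, and the Y_i⁻ partition C.
- The unions Y⁺_{≥i} = ⋃_{j≥i} Y_j⁺ and C_{≤i} = ⋃_{j≤i} Y_j⁻ are closed, and their intersection is F_i.
- The Y_i^± are smooth and meet transversally along F_i. The normal bundle of Y_i^± restricts to N_i^∓ on F_i.
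- Each Y_i^± → F_i is an equivariant tower of torsors under vector bundles. Indeed, it is the spectrum of a graded, locally polynomial algebra, which we filter by the subalgebras generated in bounded degree.

Let w_i^± be the sum of the absolute values of the weights on N_i^±. By crepancy, the volume form of V induces a nowhere vanishing n-form on Y, and t ∈ T multiplies it by tⁿ. Therefore

$$w_i^+-w_i^-=n.\tag{1}$$

### 2.3 The strata

**Lemma 2.** *Let H ⊂ G be the stabilizer of a nonzero vector, and write V = V^H ⊕ W. Put B = {v ≠ 0 : G_v = H} and Γ_H = N_Γ(H)×T. There is a projective crepant resolution Y_H → W/H with symmetry group Γ_H whose central fibre C_H satisfies*

$$Y\times_XB\cong C_H\times B,$$

*equivariantly for Γ_H and over B.*

*Proof.* The set Ω = {v : G_v ⊂ H} is open, is Γ_H-stable, and contains B. The map Ω/H → X is étale. By Lemma 1, the pullback of Y to Ω/H is the restriction of some V^H×Y_H. This gives the isomorphism.

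The group Γ_H preserves V^H and W, so it acts birationally on Y_H. The product action on V^H×Y_H is regular over Ω/H, because it is induced there by the action on Y. Hence the action on Y_H is regular near C_H. It commutes with the scaling of W, which moves every point of Y_H into any given neighbourhood of C_H. So it is regular everywhere. ∎

## 3. Decomposition of the diagonal

Let Z₁, Z₂ be Γ̄-varieties. Call a class in K^{Γ̄}(Z₁×Z₂) *decomposable* if it has the form

$$(a\circ b)^G,\qquad a\in K^\Gamma(Z_1\times\Sigma),\quad b\in K^\Gamma(\Sigma\times Z_2),$$

for some finite Γ-set Σ. Here (−)^G is the exact functor of invariants. Taking disjoint unions of the sets Σ shows that the decomposable classes form a subgroup.

Convolution makes 𝓔 = K^{Γ̄}(F×F) a ring. Its unit is Σ e_i, where e_i is the class of the diagonal of F_i. Taking G-invariants commutes with convolution by Γ̄-equivariant classes. So the decomposable classes form a two-sided ideal 𝓘 ⊂ 𝓔.

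**Proposition 3.** *For every symmetry group Γ:*

*(i) 𝓘 = 𝓔.*

*(ii) For every Γ̄-variety Z, every class in K^{Γ̄}(C×Z) is decomposable.*

We prove both statements by induction on n, for all G, Y and Γ at once. For n = 0 the group G is trivial and Y is a point, so both are clear. Let n ≥ 1, and let q be the standard character of T.

### Step 1. Away from the central fibre

A *linear family* is a Γ-stable subvariety A = ⊔_{σ∈Σ} {σ}×A_σ of Σ×V, where Σ is a finite Γ-set and the A_σ are linear subspaces. It is smooth and finite over X. Classes a ∈ K^{Γ×T}(Y×_X A) and b ∈ K^{Γ×T}(A×_X Y) give a class

$$(a\circ b)^G\in K^{\bar\Gamma\times T}(Y\times_XY).\tag{2}$$

**Claim.** *K^{Γ̄×T}(Y×_X Y) is generated by the classes (2) and the classes coming from C×C.*

Let X_d ⊂ X be the image of the union of {0} and all subspaces V^{G_v} of dimension at most d. Let Z_d be the preimage of X_d in Y×_X Y. Then Z₀ = C×C and Z_n = Y×_X Y.

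If all the A_σ are d-dimensional spaces V^{G_v}, then (2) is defined as a class on Z_d. By the localization sequence, it suffices to show for d ≥ 1 that the restrictions of these classes generate the K-group of Z_d∖Z_{d−1}.

This set is a disjoint union of open pieces, indexed by the Γ-conjugacy classes of stabilizers H with dim V^H = d. Fix H and use the notation of Lemma 2. The map from B to its image in X is a torsor under N_G(H)/H. By induction of groups, descent and Lemma 2, the equivariant K-group of the corresponding piece is

$$K^{\Gamma_H/H}(C_H\times B\times C_H).$$

Since dim W < n, we may apply (ii) to Y_H, with Z = B×C_H. Thus every element of this group has the form (a₀∘b₀)^H, where

$$a_0\in K^{\Gamma_H}(C_H\times\Sigma'),\qquad b_0\in K^{\Gamma_H}(\Sigma'\times B\times C_H)$$

for some finite Γ_H-set Σ′.

Consider the linear family A = (Γ×T) ×_{Γ_H} (Σ′×V^H) and its open subset A° = (Γ×T) ×_{Γ_H} (Σ′×B). By Lemma 2, the classes a₀ ⊠ 𝒪_B and b₀ induce classes on Y×_X A° and A°×_X Y. Extend them to classes a on Y×_X A and b on A×_X Y.

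The part of A over X_d∖X_{d−1} is exactly A°. Over this stratum, pushing forward and taking G-invariants amounts to summing over Σ′, taking H-invariants, and descending along N_G(H)/H. Hence (a∘b)^G restricts to (a₀∘b₀)^H on our piece, and to zero on the other pieces. This proves the claim.

In particular, the diagonal of Y can be written as

$$[\mathcal O_{\Delta_Y}]=\sum_k(a_k\circ b_k)^G+c,\qquad c\in K^{\bar\Gamma\times T}(C\times C).\tag{3}$$

### Step 2. Restriction to the fixed locus

Push (3) forward to Y×Y and restrict it to F×F. We obtain an identity in K^{Γ̄×T}(F×F) = 𝓔[q^{±1}]. Write c_F for the resulting restriction of c.

Consider a term (a∘b)^G. The restriction of a to F×A is supported on F×Σ×{0}, so it is the pushforward of a class a′ on F×Σ. By base change and the projection formula,

$$(a\circ b)|_{F\times F}=a'\circ(b|_{\Sigma\times F}).$$

The torus T acts trivially on F and Σ. Expanding in q shows that the G-invariant part of this class lies in 𝓘[q^{±1}].

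Regard classes on F as elements of 𝓔 through the diagonal. The left side of (3) restricts to

$$\lambda=\sum_i\lambda_i^+\lambda_i^-,\qquad \lambda_i^\pm=\sum_k(-1)^k\textstyle\bigwedge^k(N_i^\pm)^\vee .$$

Therefore

$$c_F\equiv\lambda\pmod{\mathcal I[q^{\pm1}]}.\tag{4}$$

The Laurent polynomial λ_i⁺ has highest term 1. Its lowest term is ±q^{−w_i⁺} times a line bundle. Likewise λ_i⁻ has lowest term 1, and its highest term is ±q^{w_i⁻} times a line bundle. So λ is invertible in both 𝓔((q)) and 𝓔((q⁻¹)).

### Step 3. Concentration

We need the following form of Thomason's concentration theorem.

*There is a Laurent polynomial p ∈ R(Γ̄)[q^{±1}], whose extreme coefficients are units, such that pc is the pushforward of a class γ ∈ 𝓔[q^{±1}] on F×F.*

To see this, embed C×C equivariantly in ℙ(E), where E = ⊕ E_k q^k. The equivariant K-ring of ℙ(E) is R(Γ̄)[q^{±1}][x]/(∏ P_k), where the monic polynomial P_k(x) is the projective bundle relation for E_k q^k. The class of ℙ(E_k) is a unit times ∏_{l≠k} P_l.

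For k ≠ l, the resultant of P_k and P_l is a unit times Σ_j (−1)^j ⋀^j(E_k^∨ ⊗ E_l q^{l−k}). Its extreme coefficients are units. After inverting these resultants, the polynomials ∏_{l≠k} P_l generate the unit ideal.

Hence some power p of the product of the resultants vanishes in the K-ring of ℙ(E)∖ℙ(E)^T. It therefore kills the K-group of the closed subset (C×C)∖(F×F). The localization sequence now gives γ.

### Step 4. The residue argument

We prove e_i ∈ 𝓘 by descending induction on i. Assume e_j ∈ 𝓘 for all j > i.

Let α ∈ K^{Γ̄×T}(F×Y) be the class of the structure sheaf of the closure of

$$\{(\lim_{t\to0}ty,\;y):y\in Y_i^+\}.$$

Let β ∈ K^{Γ̄×T}(Y×F) be its transpose. Write α_F and β_F for their restrictions to F×F.

The class α is supported on F_i×Y⁺_{≥i}, so α_F e_j = 0 for j < i. Near F_i×F_i, it is the pushforward of the graph of Y_i⁺ → F_i along F_i×Y_i⁺ ⊂ F_i×Y. The self-intersection formula gives α_F e_i = λ_i⁻. The same applies to β. By the assumption on the e_j,

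$$\alpha_F\equiv\beta_F\equiv\lambda_i^-\pmod{\mathcal I[q^{\pm1}]}.\tag{5}$$

Since C×C is projective, the convolution

$$\Psi=\alpha\circ c\circ\beta$$

is defined. It is a *Laurent polynomial*: Ψ ∈ 𝓔[q^{±1}]. By Step 3 and the projection and self-intersection formulas,

$$p\,\Psi=\alpha_F\,\gamma\,\beta_F,\qquad p\,c_F=\lambda\,\gamma\,\lambda .$$

The element p is central, and is invertible in both rings of Laurent series. So in each of these rings

$$\Psi=\alpha_F\,\lambda^{-1}c_F\,\lambda^{-1}\beta_F .$$

Reduce modulo 𝓘 and use (4) and (5). We find that

$$\Psi=\lambda_i^-\,(\lambda_i^+)^{-1}\quad\text{both in }(\mathcal E/\mathcal I)((q))\text{ and in }(\mathcal E/\mathcal I)((q^{-1})).$$

Now compare the coefficients of q^{w_i⁺}.

- The expansion in increasing powers of q begins with ±L q^{w_i⁺}, where L is a Γ̄-equivariant line bundle on F_i.
- The expansion in decreasing powers contains only exponents at most w_i⁻. By (1), w_i⁻ < w_i⁺.

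Both expansions equal the same Laurent polynomial Ψ modulo 𝓘. Hence L ∈ 𝓘, and so e_i = L⁻¹L ∈ 𝓘. This proves (i).

### Step 5. Proof of (ii)

By (i), we can write 1 = (a∘b)^G in 𝓔. Every x ∈ K^{Γ̄}(F×Z) is then decomposable, because x = (a∘(b∘x))^G. By homotopy invariance, every class on Y_i⁻×Z is decomposable.

A decomposable class on Y_i⁻×Z extends to a decomposable class on C_{≤i}×Z: extend its first factor. The localization sequence and induction on i now show that every class on C_{≤i}×Z is decomposable. This completes the proof of Proposition 3. ∎

*Remark.* The strict inequality w_i⁺ > w_i⁻ is essential. Blow up the origin of ℂ³, and then a smooth cubic in the exceptional plane. The resulting non-crepant resolution has a fixed elliptic curve with normal weights (1,−1), and its K₀ is not finitely generated.

## 4. Proof of Theorem A

Take Γ = G, so that the F_i are connected. Write Σ as a union of orbits G/G_σ. A decomposable class is then a sum of classes (a ⊠ b)^{G_σ}, where G_σ acts trivially on F. Splitting a and b into isotypic parts, Proposition 3(i) gives

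$$[\mathcal O_{\Delta_{F_i}}]=\sum_j a_{ij}\boxtimes b_{ij}\quad\text{in }K_0(F_i\times F_i).\tag{6}$$

We draw the standard consequences of such a formula (compare [CG, §5.6]).

Every x ∈ K₀(F_i) satisfies x = Σ_j χ(b_{ij}x) a_{ij}. So K₀(F_i) is free of finite rank, and we may rewrite (6) with the a_{ij} forming a basis. Then χ(b_{ij}a_{ik}) = δ_{jk}. Thus the a_{ij} and b_{ij} define mutually inverse K-theoretic correspondences between F_i and a finite set of points. In other words, F_i has integral K-motive *of unit type*.

These correspondences act on algebraic K-theory, and on topological K-theory by [BFM]. Hence

$$K_0(F_i)\otimes K_m(Z)\cong K_m(F_i\times Z),\qquad K_0(F_i)\cong K^0_{\rm top}(F_i),\qquad K^1_{\rm top}(F_i)=0.$$

By homotopy invariance, the same holds for Y_i⁺.

**Parts (1) and (2).** Let Y_{≤i} = Y∖Y⁺_{≥i+1}. This is open in Y, and contains Y_i⁺ as a smooth closed subvariety with complement Y_{≤i−1}. Consider the Gysin sequence

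$$\cdots\to K_m(Y_i^+\times Z)\to K_m(Y_{\le i}\times Z)\to K_m(Y_{\le i-1}\times Z)\to\cdots$$

Suppose inductively that K₀(Y_{≤i−1}) is free and that the third term equals K₀(Y_{≤i−1}) ⊗ K_m(Z). Restriction is surjective on K₀, and therefore on all these groups. So the sequence breaks into short exact sequences. Taking Z to be a point shows that K₀(Y_{≤i}) is free. The five lemma then gives the Künneth formula for Y_{≤i}.

Comparison with the topological Gysin sequence gives K₀(Y) ≅ K⁰_top(Y) and K¹_top(Y) = 0 in the same way.

By Batyrev's theorem [Ba; DL], Y has no odd rational cohomology, and dim H²ⁱ(Y,ℚ) is the number of conjugacy classes of age i. So K₀(Y) has the same rank as R(G). Since K_m^G(V) = R(G) ⊗ K_m(ℂ), part (1) follows.

For the pairing, pull a_{ij} back to Y_i⁺ and extend it to Y⁺_{≥i}. These classes form a basis of K₀(Y). Pull b_{kl} back to Y_k⁻ and extend it to C_{≤k}. These classes generate the Grothendieck group of C. For k < i the supports are disjoint. For k = i, transversality shows that the pairing is δ_{jl}. The pairing matrix is therefore unitriangular, which proves (2).

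**Part (3).** Apply the Chern character to (6) and take the component of codimension dim F_i. This writes the diagonal as a sum of exterior products in CH\*(F_i×F_i)_ℚ. So the identity of the Chow motive of F_i factors through a finite sum of Tate motives ℚ(a)[2a]. The motive of F_i is therefore itself such a sum.

The Gysin triangles of the filtration Y_{≤i} split, because Hom(ℚ(a)[2a], ℚ(b)[2b+1]) = 0 for all a and b. So the motive of Y is a sum of Tate motives ℚ(a)[2a]. Batyrev's theorem gives the multiplicities.

**Part (4).** If n ≤ 4, then dim F_i ≤ 3 by (1) of §2.2. Gorchinskiy [Go] proved that a smooth projective complex variety of dimension at most three whose integral K-motive is of unit type has integral Chow motive a sum of Tate motives. The proof of part (3) now applies over ℤ. ∎

## 5. Proof of Theorem B

Let DM(S) be the category of constructible rational motives over S. We use the six operations, localization and continuity [CD]. Continuity says that objects and morphisms at a point z spread out over a dense open subset of its closure, uniquely after further shrinking. Write 𝓜_z for the pullback of 𝓜 to the residue field at z.

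We also use the Chow weight structure [Bo, H], through the following facts.

- ℚ_S(a)[2a] has weight zero when S is smooth.
- Proper pushforward, étale pullback and passage to direct summands preserve weights.
- Weights can be tested on a stratification, using i\* for weights ≤ 0 and i^! for weights ≥ 0.
- If 𝓜 and 𝓝 have weight zero and U is open, then Hom(𝓜,𝓝) → Hom(𝓜|_U,𝓝|_U) is surjective. Indeed, the obstruction lies in Hom(i\*𝓜, i^!𝓝[1]) = 0, where i is the inclusion of the complement.

Call a motive over a field *pure Artin–Tate* if it is a finite sum ⊕ L_i(−i)[−2i], where the L_i are Artin motives, that is, rational Galois representations with finite image. These motives form a semisimple category with finite-dimensional Hom spaces, closed under direct summands.

### 5.1 Gluing

The next lemma replaces the Mayer–Vietoris argument. It needs no globally defined comparison map.

**Lemma 4.** *Let 𝓜, 𝓝 ∈ DM(X) have weight zero. Suppose that at every scheme point z the motives 𝓜_z and 𝓝_z are pure Artin–Tate and isomorphic. Then 𝓜 ≅ 𝓝.*

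*Proof.* We first show that every endomorphism θ of 𝓜 satisfies a nonzero polynomial over ℚ. This holds at each point, since End(𝓜_z) is finite-dimensional. By continuity and Noetherian induction, it holds on each stratum of a finite stratification.

Suppose that P₁(θ) vanishes on an open set, with inclusion j, and that P₂(θ) vanishes on its complement. Then P₂(θ) factors through j_!j\*𝓜 → 𝓜, and P₁(θ) kills this map. So (P₁P₂)(θ) = 0. Induction on the number of strata proves the assertion. It holds equally for 𝓝.

Now use Noetherian induction on a closed set Z outside which both motives vanish. The case Z = ∅ is trivial. Otherwise, spread out an isomorphism at a generic point of Z. This gives an open set U meeting Z and an isomorphism 𝓜|_U ≅ 𝓝|_U. Extend it and its inverse to morphisms φ: 𝓜 → 𝓝 and ψ: 𝓝 → 𝓜.

Choose a polynomial t^k Q(t), with Q(0) ≠ 0, which kills both ψφ and φψ. Choose a polynomial e with e ≡ 0 mod t^k and e ≡ 1 mod Q. The idempotents e(ψφ) and e(φψ) give decompositions

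$$\mathcal M=\mathcal M_1\oplus\mathcal M_0,\qquad \mathcal N=\mathcal N_1\oplus\mathcal N_0,$$

which φ and ψ respect. Both composites are invertible on the first summands and nilpotent on the second.

Thus 𝓜₁ ≅ 𝓝₁. On U both composites are the identity, so 𝓜₀ and 𝓝₀ vanish outside Z∖U. They have weight zero, and by semisimple cancellation their stalks are isomorphic. By induction 𝓜₀ ≅ 𝓝₀. ∎

We apply the lemma to

$$\mathcal M=f_*\mathbb Q_Y,\qquad \mathcal N=\bigoplus_\alpha\pi_{\alpha*}\mathbb Q_{I_\alpha}(-a_\alpha)[-2a_\alpha].$$

### 5.2 Both motives have weight zero

For 𝓜 this holds because Y is smooth and f is proper.

Having weight zero is an étale-local property. Indeed, an étale cover is finite over the strata of a suitable stratification. For a finite étale cover, a rational motive is a summand of the pushforward of its pullback.

Each I_α is étale-locally a quotient U/H, with U smooth and H finite. The motive ℚ_{U/H} is the H-invariant summand of the pushforward of ℚ_U [CD, §3.3]. So ℚ_{I_α} has weight zero, and hence so does 𝓝.

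### 5.3 The stalks are pure Artin–Tate

For 𝓝 this follows from proper base change, since the π_α are finite.

Let z ∈ X have closure Z. Choose a closed point x ∈ Z near which the order of the stabilizers of 𝒳 is constant along Z. Let H be the stabilizer at x and V its tangent representation. Étale-locally at x, the orbifold is [V/H], and Z maps into V^H.

By Lemma 1, the reduced geometric fibre of f over z is a base change of the central fibre C_H of a projective crepant resolution of W/H. The variety C_H is filtered by affine bundles over the fixed components. These have Tate motives by §4, and the localization triangles split as they did there.

So 𝓜_z becomes a sum of motives ℚ(−i)[−2i] over the algebraic closure of the residue field. By continuity, this already happens over a finite extension. As 𝓜_z is a summand of the pushforward from that extension, it is pure Artin–Tate.

### 5.4 The stalks are isomorphic

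It remains to compare monodromy representations. For a variety Z let

$$P(Z)=\sum_{k,m}(-1)^k\dim\operatorname{gr}^W_mH^k_c(Z,\mathbb Q)\,t^m$$

be its virtual Poincaré polynomial. Yasuda's McKay correspondence [Y, §1], which does not require properness, gives

$$P(Y)=\sum_\alpha t^{2a_\alpha}P(I_\alpha)$$

for every crepant resolution of a Gorenstein orbifold.

Let S′ be a closed subvariety of an affine étale X-variety U′. Apply the formula over U′ and over U′∖S′, and subtract. This gives

$$P(Y\times_XS')=\sum_\alpha t^{2a_\alpha}P(I_\alpha\times_XS').\tag{7}$$

Fix z ∈ X. By §5.3 and continuity, there is a smooth dense open subset S of its closure such that

$$\mathcal M|_S\cong\bigoplus_iL_i(-i)[-2i],\qquad \mathcal N|_S\cong\bigoplus_iL_i'(-i)[-2i].$$

Here L_i and L_i′ are rational representations of the group Λ of a connected finite étale Galois cover S̃ → S.

After shrinking S, each intermediate cover S′ = S̃/Λ′ is closed in an affine étale X-variety: lift the minimal polynomial of a primitive element. By proper base change and Hodge realization over ℂ, equation (7) becomes

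$$\sum_it^{2i}P\big((H_c^*(\tilde S)\otimes L_i)^{\Lambda'}\big)=\sum_it^{2i}P\big((H_c^*(\tilde S)\otimes L_i')^{\Lambda'}\big).$$

The i-th term on the left has degree at most 2i + 2 dim S. Its coefficient in that degree is dim L_i^{Λ′}, since S̃ is irreducible. The same holds on the right.

Suppose L_j ≅ L_j′ for all j > i. Cancel those terms and compare the coefficients of t^{2i+2 dim S}. We get

$$\dim L_i^{\Lambda'}=\dim (L_i')^{\Lambda'}\quad\text{for every subgroup }\Lambda'\subset\Lambda.$$

A rational representation of a finite group is determined by the dimensions of its invariants under cyclic subgroups [Se, §13.1]. Hence L_i ≅ L_i′. Descending induction on i gives 𝓜_z ≅ 𝓝_z.

Lemma 4 now gives 𝓜 ≅ 𝓝. Taking motivic cohomology gives the statements on Chow groups. For projective X, pushing forward to Spec ℂ gives the isomorphism of Chow motives. This proves Theorem B. ∎

## References

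- [Ba] V. Batyrev, *Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs*, J. Eur. Math. Soc. 1 (1999).
- [BB] A. Białynicki-Birula, *Some theorems on actions of algebraic groups*, Ann. of Math. 98 (1973).
- [BFK] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. reine angew. Math. 746 (2019).
- [BFM] P. Baum, W. Fulton, R. MacPherson, *Riemann–Roch and topological K-theory for singular varieties*, Acta Math. 143 (1979).
- [BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004).
- [BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).
- [Bo] M. Bondarko, *Weights for relative motives: relation with mixed complexes of sheaves*, IMRN (2014).
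- [CD] D.-C. Cisinski, F. Déglise, *Triangulated Categories of Mixed Motives*, Springer, 2019.
- [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
- [dCM] M. de Cataldo, L. Migliorini, *The Chow motive of semismall resolutions*, Math. Res. Lett. 11 (2004).
- [DL] J. Denef, F. Loeser, *Motivic integration, quotient singularities and the McKay correspondence*, Compositio Math. 131 (2002).
- [FT] L. Fu, Z. Tian, *Motivic multiplicative McKay correspondence for surfaces*, arXiv:1709.01714.
- [FTV] L. Fu, Z. Tian, C. Vial, *Motivic hyper-Kähler resolution conjecture, I*, Geom. Topol. 23 (2019).
- [Go] S. Gorchinskiy, *Integral Chow motives of threefolds with K-motives of unit type*, Bull. Korean Math. Soc. 54 (2017).
- [GV] G. Gonzalez-Sprinberg, J.-L. Verdier, *Construction géométrique de la correspondance de McKay*, Ann. Sci. ÉNS 16 (1983).
- [H] D. Hébert, *Structure de poids à la Bondarko sur les motifs de Beilinson*, Compositio Math. 147 (2011).
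- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of SL(3,ℂ)*, arXiv:alg-geom/9411010.
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [Kal] D. Kaledin, *McKay correspondence for symplectic quotient singularities*, Invent. Math. 148 (2002).
- [Kaw] Y. Kawamata, *Log crepant birational maps and derived categories*, J. Math. Sci. Univ. Tokyo 12 (2005); *Derived categories of toric varieties III*, Eur. J. Math. 2 (2016).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [LP] E. Lupercio, M. Poddar, *The global McKay–Ruan correspondence via motivic integration*, arXiv:math/0308200.
- [PR] F. Perroni, A. D. Rahm, *On Ruan's cohomological crepant resolution conjecture for the complexified Bianchi orbifolds*, arXiv:1109.5923.
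- [R1] M. Reid, *McKay correspondence*, arXiv:alg-geom/9702016.
- [R2] M. Reid, *La correspondance de McKay*, Séminaire Bourbaki 867, arXiv:math/9911165.
- [Se] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.
- [Th] R. Thomason, *Algebraic K-theory of group scheme actions*, Ann. of Math. Stud. 113 (1987).
- [VZ] A. Vishik, K. Zainoulline, *Motivic splitting lemma*, Doc. Math. 13 (2008).
- [W] C.-L. Wang, *K-equivalence in birational geometry*, arXiv:math/0204160.
- [Y] T. Yasuda, *Motivic integration over Deligne–Mumford stacks*, Adv. Math. 207 (2006), arXiv:math/0312115.
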